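# Smale's centralizer problem for partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\in\{2,3,\dots,\infty\}$, the $C^r$-generic partially hyperbolic diffeomorphism of a closed manifold commutes with no $C^r$ diffeomorphism other than its own iterates. The same holds among volume-preserving and among symplectic diffeomorphisms. Only one strong bundle is needed, and nothing is assumed about the center. The proof uses no periodic points. It is a counting argument on perturbations supported along one strong stable disc.

## 1. Introduction

Let $M$ be a closed connected smooth manifold. A diffeomorphism $f\in\mathrm{Diff}^r(M)$ has *trivial centralizer* if the only elements of $\mathrm{Diff}^r(M)$ commuting with it are the iterates $f^k$, $k\in\mathbb Z$. Smale's twelfth problem [Sm] asks whether such diffeomorphisms are dense. A stronger form asks whether they are residual (see [BCW1, Question 1]).

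### Previous results

For $r=1$ the problem was solved by Bonatti, Crovisier and Wilkinson [BCW1], who also treated the volume-preserving and symplectic cases [BCW2]. Their perturbations are specific to the $C^1$ topology. For $r\ge2$ the problem is open; see [DWWX] for a recent account. The main known cases are the following.

* **The circle:** Kopell [Ko].
* **Uniformly hyperbolic systems:** Palis and Yoccoz [PY] treated $C^\infty$ Axiom A diffeomorphisms with strong transversality, and Fisher [Fi] weakened the transversality assumption. For finite $r$, Rocha and Varandas [RV] treated hyperbolic basic sets and transitive Anosov diffeomorphisms.
* **Special partially hyperbolic systems:** Burslem [Bu] proved generic triviality in certain classes of $C^\infty$ partially hyperbolic diffeomorphisms. These include the non-conservative perturbations of time-one maps of geodesic flows in negative curvature and of circle extensions of Anosov maps.

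A related line of work was begun by Damjanović, Wilkinson and Xu [DWX] and continued in [BG, Wa, WW], among others. It classifies the possible centralizers near algebraic models and for discretized Anosov flows. These results depend on the structure of the center foliation of the model.

### The result

Fix $r\in\{2,3,\dots,\infty\}$. Let $\mathcal D^r$ be one of the following groups, with the $C^r$ topology:

* $\mathrm{Diff}^r(M)$;
* the subgroup preserving a given smooth volume form;
* the subgroup preserving a given smooth symplectic form.

Each is a second countable Baire space.

We say that $f$ has a *strong stable bundle* $E$ if there are a continuous $Df$-invariant splitting $TM=E\oplus F$ into nonzero bundles and an integer $k\geq1$ such that
$$\|Df^k|_{E(x)}\|<\min\big\{1,\ \|(Df^k|_{F(x)})^{-1}\|^{-1}\big\}\qquad\text{for all }x\in M.$$
We call $f$ *partially hyperbolic* if $f$ or $f^{-1}$ has a strong stable bundle. This is the weakest of the usual definitions, and it includes every splitting $E^s\oplus E^c\oplus E^u$. The partially hyperbolic elements form an open set $\mathcal{PH}^r\subset\mathcal D^r$.

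**Theorem.** *There is a residual set $\mathcal R\subset\mathcal{PH}^r$ with the following property. If $f\in\mathcal R$, and $g$ is a diffeomorphism of $M$ of class $C^{1+\alpha}$ for some $\alpha>0$ with $fg=gf$, then $g=f^k$ for some $k\in\mathbb Z$. In particular, the $C^r$-generic partially hyperbolic diffeomorphism has trivial centralizer.*

Together with [BCW1, BCW2], this answers Smale's question for partially hyperbolic diffeomorphisms in every regularity $r=1,2,\dots,\infty$. The center may have any dimension. We assume no dynamical coherence, bunching, accessibility or transitivity, and no periodic points.

For example, the theorem applies throughout a $C^1$-neighborhood of any toral automorphism with an eigenvalue off the unit circle, or of the time-one map of any frame flow in negative curvature. It also has the following consequence.

**Corollary.** *Let $\dim M=3$. In the open subset of $\mathrm{Diff}^r(M)$ formed by the $C^1$-robustly transitive diffeomorphisms, trivial centralizer is $C^r$-generic.*

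*Proof.* By [BDP], such a diffeomorphism has a dominated splitting $E_1\oplus\dots\oplus E_l$, $l\ge2$, with volume uniformly contracted on $E_1$ and uniformly expanded on $E_l$. In dimension three one of these two bundles is a line, so the diffeomorphism is partially hyperbolic. ∎

We do not settle Smale's problem outside $\mathcal{PH}^r$, and we do not claim that $\mathcal R$ contains an open set.

### The idea

Our argument resembles the principle of "pathology and asymmetry" in [DWX]. There, a symmetry must respect the conditional measures of volume on center leaves. A symmetry fixing the center leaves is therefore determined by one number, and pathological conditional measures leave almost no room for it.

In our generality there is no center foliation and possibly no invariant volume. We work with volume on strong stable leaves, and we create a pathology by perturbation. A symmetry $g$ is constrained on a strong stable disc in two ways.

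1. The *past* determines the values of $g$ at many points of the disc, given its value at one point and a rough knowledge of $g$.
2. The *future* determines the Jacobian of $g$ along the disc, given its Jacobian at one point.

We place $q$ tiny switches on the disc, each of which distorts leaf volume. If every setting of the switches admitted a nontrivial symmetry, two different settings would have symmetries with almost the same data. At a switch where these settings differ, the two constraints contradict each other.

Several ingredients have precedents. Jacobian distortion along stable manifolds, and compact classes of symmetries in a Baire argument, are used in [BCW1, BCW2]. Lemma 5 is a variant of the nested-set constructions of non-dense orbits, as in [Ur]. The counting in Lemma 3 is in the spirit of Yao's "box problem" [Ya].

## 2. Preliminaries

We use the following standard facts.

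**(F1)** Having a strong stable bundle of a given dimension $s$ is a $C^1$-open condition. This bundle $E_f$ is unique and depends continuously on $f$ in the $C^1$ topology [BDV, Appendix B]. By uniqueness, every $C^1$ diffeomorphism commuting with $f$ preserves $E_f$.

**(F2)** If $f$ is $C^r$ with $r\ge2$, then $E_f$ is tangent to an invariant foliation $W^s_f$ whose leaves are $C^r$ and uniformly $C^2$ [HPS]. In particular $x\mapsto E_f(x)$ is uniformly Lipschitz along leaves. Since $f$ contracts leaves exponentially, the functions $x\mapsto\log|\det Df^k|_{E_f(x)}|$ are Lipschitz along leaves, uniformly in $k\geq0$.

**(F3)** For a suitable smooth Riemannian metric, the inequality defining a strong stable bundle holds with $k=1$ [Go].

**(F4)** Smooth symplectic diffeomorphisms are $C^r$-dense among $C^r$ symplectic diffeomorphisms [Ze].

Inversion is a homeomorphism of $\mathcal D^r$ that preserves centralizers, and $\mathcal D^r$ is second countable. So it suffices to prove the theorem in some neighborhood of each $f_*\in\mathcal D^r$ having a strong stable bundle.

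Fix such an $f_*$, with splitting $E\oplus F$ and a metric as in (F3). Put $d=\dim M$ and $s=\dim E$, so that $1\le s<d$. Define the cone field
$$\mathcal C=\{v=v_E+v_F:\ |v_F|\le|v_E|\}.$$
Given a small $\varepsilon>0$, call $(x,y)$ a *stable pair* if $\operatorname{dist}(x,y)\le\varepsilon$ and $\exp_x^{-1}y\in\mathcal C$.

**Lemma 1.** *There are an open neighborhood $\mathcal U$ of $f_*$ in $\mathcal D^r$, constants $A,L\ge2$, $\lambda\in(0,1)$, $\varepsilon>0$, and a smooth function $\nu:M\to[L^{-1},\lambda]$ such that the following hold for all $f\in\mathcal U$ and $k\geq0$. Write $\nu_k(x)=\prod_{j=0}^{k-1}\nu(f^jx)$.*

*(a) The maps $f^{\pm1}$ are $L$-Lipschitz. The map $f$ has an $s$-dimensional strong stable bundle $E_f$, whose nonzero vectors lie in the interior of $\mathcal C$.*

*(b) If $v\in T_xM$ and $Df^kv\in\mathcal C$, then $|Df^kv|\le A\nu_k(x)|v|\le A\lambda^k|v|$.*

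*(c) If $(x,y)$ is a stable pair and $\operatorname{dist}(f^{-j}x,f^{-j}y)\le\varepsilon$ for $0\le j\le k$, then $(f^{-k}x,f^{-k}y)$ is a stable pair and*
$$\operatorname{dist}(x,y)\le A\lambda^k\operatorname{dist}(f^{-k}x,f^{-k}y).$$

*(d) If $(x,y)$ is not a stable pair and $\operatorname{dist}(f^jx,f^jy)\le\varepsilon$ for $0\le j\le k$, then*
$$\operatorname{dist}(f^kx,f^ky)\ge A^{-1}\lambda^{-k}\nu_k(x)\operatorname{dist}(x,y).$$

*Proof.* Choose a smooth $\nu$ and $\lambda<1$ with
$$\|Df_*|_{E(x)}\|<\nu(x)<\lambda\min\{1,\|(Df_*|_{F(x)})^{-1}\|^{-1}\}.$$
By (F1), item (a) holds for large $L$ and small $\mathcal U$.

Use the norm $\|v\|=\max(|v_E|,|v_F|)$. Let $v\in T_xM$ with $\|v\|=1$, and let $w=Df_*v$. Then $|w_E|<\nu(x)$. If $|v_F|=1$, then also $|w_F|>\nu(x)/\lambda$.

These are strict inequalities on compact sets, so they persist under small errors. Take $\mathcal U$ and $\varepsilon$ small and let $f\in\mathcal U$. Suppose that either $w=Df\,v$, or
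$$v=\exp_x^{-1}y,\qquad w=\exp_{fx}^{-1}fy,\qquad \operatorname{dist}(x,y)\le\varepsilon.$$
Then $|w_E|\le\nu(x)\|v\|$, and $|w_F|\ge\lambda^{-1}\nu(x)\|v\|$ whenever $v\notin\mathcal C$. Consequently:

* if $v\notin\mathcal C$, then $w\notin\mathcal C$ and $\|w\|\ge\lambda^{-1}\nu(x)\|v\|$;
* if $w\in\mathcal C$, then $v\in\mathcal C$ and $\|w\|\le\nu(x)\|v\|$.

Iterating gives (b)–(d), with $A$ accounting for the change of norm. ∎

## 3. Reduction to one proposition

Embed $M$ isometrically in some $\mathbb R^{d'}$, and measure $C^{1+\alpha}$ norms of maps $M\to\mathbb R^{d'}$ in a fixed finite atlas. For an integer $K\ge2$, let $\mathcal G_K$ be the set of $C^1$ diffeomorphisms $g$ such that $g^{\pm1}$ are $K$-Lipschitz and $\|g\|_{C^{1+1/K}}\le K$. By Arzelà–Ascoli, $\mathcal G_K$ is compact in the $C^1$ topology. Every diffeomorphism with Hölder derivative lies in some $\mathcal G_K$.

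For $\beta\ge1$, let $m(\beta)$ be the least positive integer with
$$\lambda^{-m(\beta)}\ge100A^2\beta.$$
Put $\beta_1=K+L^{m(K)}$, and fix an integer $T=T(K)$ with
$$T\ge m(\beta_1)\ge m(K),\qquad \frac{16AK\lambda^T}{1-\lambda}\le\frac1{20}.\tag{1}$$

For $p\in M$ and $\eta>0$, let $\mathcal B(K,p,\eta)$ be the set of $f\in\mathcal U$ that commute with some $g\in\mathcal G_K$ such that
$$\operatorname{dist}(f^kp,gp)\ge\eta\quad(|k|\le T),\qquad \operatorname{dist}(f^kp,p)\ge\eta\quad(1\le|k|\le T).\tag{2}$$
We call such a $g$ a *witness* for $f$. Since $\mathcal G_K$ is compact, $\mathcal B(K,p,\eta)$ is closed in $\mathcal U$.

**Proposition 2.** *The set $\mathcal B(K,p,\eta)$ has empty interior.*

*Proof of the Theorem, assuming Proposition 2.* Let $Q\subset M$ be countable and dense. Remove from $\mathcal U$ all the sets $\mathcal B(K,p,1/j)$ with $K\geq 2$, $p\in Q$ and $j\ge1$. What remains is residual in $\mathcal U$. Let $f$ belong to it, and let $g\in\mathcal G_K$ commute with $f$.

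Condition (2) fails for every $p\in Q$ and every $\eta>0$. Hence the finitely many closed sets
$$\{g=f^k\}\quad(|k|\le T),\qquad \operatorname{Fix}(f^k)\quad(1\le k\le T)$$
cover $Q$. They therefore cover $M$, and the union of their interiors is dense.

Since $f$ contracts $E_f$, no nonzero iterate of $f$ has a fixed point at which its derivative is the identity. This has two consequences. First, each $\operatorname{Fix}(f^k)$ has empty interior. So the closed sets
$$M_k=\{x:\ gx=f^kx,\ Dg(x)=Df^k(x)\},\qquad|k|\le T,$$
cover a dense set, and thus cover $M$. Second, the sets $M_k$ are pairwise disjoint. As $M$ is connected, one of them equals $M$. ∎

The rest of the paper proves Proposition 2. Write $\mathcal B=\mathcal B(K,p,\eta)$ and $\alpha=1/K$. **Suppose that $f$ is an interior point of $\mathcal B$.** In the symplectic case we may assume, by (F4), that $f$ is $C^\infty$.

## 4. The perturbations

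### A chart and a vector field

Identify $\mathbb R^s$ with $\mathbb R^s\times\{0\}\subset\mathbb R^d$. There is a $C^r$ chart $\Phi$, defined near $0\in\mathbb R^d$, with $\Phi(0)=p$, which sends $\mathbb R^s$ into $W^s_f(p)$. We can also require it to pull the volume or symplectic form back to the standard one.

* In the volume-preserving case, take smooth volume-preserving coordinates in which the local leaf is the graph of a $C^r$ function $\zeta$. Then compose with the shear $(u,w)\mapsto(u,w+\zeta(u))$.
* In the symplectic case the leaf is smooth. It is isotropic, because $f$ preserves the symplectic form and contracts $E_f$. So there are Darboux coordinates $(x,y)$ in which it is $\{y=0,\ x_i=0\text{ for }i>s\}$.

Give $\mathbb R^d$ the Euclidean norm for which $D\Phi(0)$ is an isometry. Let $\theta$ be a smooth function with compact support in $\{|w|<1/2\}$, equal to $1$ on $\{|w|\le1/4\}$.

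There is a smooth vector field $X$, supported in $\{|w|<1/2\}$, whose flow preserves the relevant form and which satisfies
$$X(u)=\theta(u)\,u\qquad\text{for }u\in\mathbb R^s.$$
In the symplectic case, take the field with Hamiltonian $\theta\sum_{i\le s}x_iy_i$. In the other two cases, take the divergence-free field
$$X=\sum_{i\le s}\big(\partial_d(\theta x_ix_d)\,\partial_i-\partial_i(\theta x_ix_d)\,\partial_d\big).$$

Fix a small $\sigma>0$, and put
$$D=\Phi\big(\{u\in\mathbb R^s:|u|\le\sigma\}\big),\qquad O=B(p,3\sigma).$$
We take $\sigma$ so small that:

* $\Phi$ is $2$-bi-Lipschitz on $\{|w|\le\sigma\}$;
* any two points of $D$ form a stable pair, which is possible by Lemma 1(a);
* $16AK\sigma\le\varepsilon$ and $3\sigma(K+L^T)<\eta$.

Then $D\subset O$, and any two points of $D$ are joined in $D$ by a path of length at most $4\sigma$. By Lemma 1(b),
$$\operatorname{diam}f^kD\le4A\sigma\lambda^k\qquad(k\ge0),\tag{3}$$
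and the same bound holds in the leaf metric.

By (2), if $f'\in\mathcal B$ has witness $g'$, then
$$f'^kO\cap O=\emptyset\quad(1\le|k|\le T),\qquad f'^kg'O\cap O=\emptyset\quad(|k|\le T).\tag{4}$$

### The switches

Let $n$ be a large integer, and set
$$a=e^{-n},\qquad N=n^4,\qquad\delta=e^{-n^5},\qquad q=n^6,\qquad\rho=n^{-7}.$$
**From now on, all statements are for sufficiently large $n$.** The letter $C$ denotes constants that may depend on everything fixed so far, but not on $n$ or on any choice made after $n$.

Fix a unit vector $\xi_0\in\mathbb R^s$. For $1\le i\le q$ put
$$u_i=\frac{i\sigma}{2q}\,\xi_0,\qquad z_i=\Phi(u_i),\qquad B_i=B(z_i,\rho).$$
Then $B(z_i,2\sigma)\subset O$ and $\operatorname{dist}(z_i,z_j)\ge|i-j|\sigma/(4q)$. Since $q\rho\to0$, the balls $B_i$ are disjoint and their closures miss $p$.

A set of diameter $b$ meets at most $2+4qb/\sigma$ of the balls $B_i$. By (1), we obtain:

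> $(*)$ If $\operatorname{diam}Y_k\le4AK\sigma\lambda^k$ for $T<k\le N$, then $\bigcup_{T<k\le N} Y_k$ meets at most $2N+q/20\le q/10$ of the balls $B_i$.

Let $I$ be the set of $i$ such that $B_i$ misses $f^kD$ for all $1\le k\le N$. By (3), (4) and $(*)$, we have $|I|\ge9q/10$.

For $S\subset I$, let $h_S$ be given in the chart $\Phi$ by the time-$a$ map of the vector field
$$\sum_{i\in S}\rho\,X\big((w-u_i)/\rho\big),$$
and let $h_S$ be the identity elsewhere. Then $h_S\in\mathcal D^r$, its support lies in $\bigcup_{i\in S}B_i$, and $h_SD=D$. For $i\in S$,
$$h_S\Phi(u)=\Phi\big(u_i+e^a(u-u_i)\big)\qquad(u\in\mathbb R^s,\ |u-u_i|\le\rho/5).\tag{5}$$

Put $f_S=f\circ h_S$. By the definition of $I$,
$$f_S^k=f^k\circ h_S\ \text{ on }D,\qquad\text{and hence}\qquad f_S^kD=f^kD\qquad(1\le k\le N).\tag{6}$$

The vector field defining $h_S$ has $C^j$ norm at most $C_j\rho^{1-j}$, and $a\rho^{1-j}\to0$ for each $j$. Conjugation by the fixed chart and composition with $f$ are continuous in the $C^r$ topology. Therefore $f_S\to f$ in $\mathcal D^r$ as $n\to\infty$, uniformly in $S$.

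In particular, the $f_S$ are uniformly bounded in $C^2$, and they all lie in $\mathcal B$. Choose a witness $g_S$ for each $f_S$. We make no assumption on how $g_S$ depends on $S$.

By (F1), $Dg_S$ preserves $E_{f_S}$, and $E_{f_S}\to E_f$ uniformly. Since $\|Dg_S^{\pm1}\|\le K$, Lemma 1(a) gives
$$Dg_S(E_f)\subset\mathcal C.\tag{7}$$

Finally, let $G_S(u)=g_S\Phi(u)\in\mathbb R^{d'}$ for $u\in\mathbb R^s$ with $|u|\le\sigma$. These maps are uniformly bounded in $C^{1+\alpha}$, and $|DG_S\,\xi|\ge|\xi|/(2K)$ for all $\xi\in\mathbb R^s$.

## 5. Two settings with the same data

**Lemma 3.** *There are distinct $S_1,S_2\subset I$ with the following properties. Write $f_j,h_j,g_j,G_j$ for the objects attached to $S_j$, and put $\Sigma=\bigcup_{i\in S_1\triangle S_2}B_i$.*

1. *$\operatorname{dist}(g_1x,g_2x)\le\varepsilon$ for all $x\in M$.*
2. *$\operatorname{dist}(g_1p,g_2p)\le\delta$ and $\|DG_1(0)-DG_2(0)\|\le\delta$.*
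3. *$f_j^kg_jD\cap\Sigma=\emptyset$ for $j=1,2$ and $0\le k\le N$.*

*Proof.* Let $V(S)$ be the set of $i$ such that $B_i$ meets $f_S^kg_SD$ for some $0\le k\le N$. By (4), the times $k\le T$ contribute nothing. By (6) and (3), the set $f_S^kg_SD=g_Sf^kD$ has diameter at most $4AK\sigma\lambda^k$. So $|V(S)|\le q/10$ by $(*)$.

Attach three pieces of data to $S$.

* The pair $(V(S),\,S\cap V(S))$. The number of possible pairs is at most
$$\sum_{l\le q/10}\binom ql2^l\le10^{q/10}\Big(1+\frac2{10}\Big)^q\le(1.6)^q.$$
* The cell containing $g_S$ in a fixed finite partition of $\mathcal G_K$ into sets of $C^0$ diameter at most $\varepsilon$.
* The cell containing $(g_Sp,DG_S(0))$ in a partition into sets of diameter at most $\delta$ in each of the two coordinates. These points lie in a fixed bounded finite-dimensional set, so $e^{Cn^5}$ cells suffice.

There are at most $Ce^{Cn^5}(1.6)^q$ possible data, while there are $2^{|I|}\ge(1.8)^q$ sets $S$. As $q=n^6$, two distinct sets $S_1,S_2$ have the same data.

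Items 1 and 2 follow at once. Moreover, $S_1\triangle S_2$ is disjoint from $V(S_1)=V(S_2)$, which gives item 3. ∎

After exchanging the indices if necessary, fix $i_0\in S_1\setminus S_2$. Write $\varphi=f_1$. We have $f_2=\varphi$ outside $\Sigma$, so Lemma 3(3) gives
$$\varphi^kg_j=f_j^kg_j=g_jf_j^k\quad\text{on }D\qquad(j=1,2,\ \ 0\le k\le N).\tag{8}$$

## 6. The past determines the symmetry

Call $x\in D$ *free* if $\varphi^{-k}x\notin\Sigma\cup g_1^{-1}\Sigma$ for all $k\ge1$.

**Lemma 4.** *If $x$ is free, then $\operatorname{dist}(g_1x,g_2x)\le C\lambda^N$.*

*Proof.* Put $y_j=g_jx$. There are two cases.

*Case 1: $(y_1,y_2)$ is a stable pair.* For $k\ge1$, the points $\varphi^{-k}x$ and $\varphi^{-k}y_1=g_1\varphi^{-k}x$ lie outside $\Sigma$. These two backward orbits are therefore also backward orbits of $f_2$. Hence
$$f_2^{-k}y_1=g_1(\varphi^{-k}x),\qquad f_2^{-k}y_2=g_2(f_2^{-k}x)=g_2(\varphi^{-k}x).$$
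By Lemma 3(1), these points are $\varepsilon$-close for all $k\geq 0$. Lemma 1(c), applied to $f_2$, gives $y_1=y_2$.

*Case 2: $(y_1,y_2)$ is not a stable pair.* Put $w_j=g_jp$ and let $0\le k\le N$. By Lemma 3(2),
$$\operatorname{dist}(\varphi^kw_1,\varphi^kw_2)\le L^N\delta.$$
By (8) and (6), $\varphi^kg_jD=g_jf^kD$. Thus
$$\operatorname{diam}\varphi^k(g_1D\cup g_2D)\le8AK\sigma\lambda^k+L^N\delta\le\varepsilon.\tag{9}$$

Form the products $\nu_N$ along $\varphi$-orbits. The function $\log\nu$ is Lipschitz and $NL^N\delta\le1$. Summing the first bound in (9) over $k$ therefore gives
$$\nu_N(y)\le C\nu_N(y_1)\qquad\text{for all }y\in g_1D\cup g_2D.$$

Join $p$ to $x$ by a path $\gamma$ in $D$ of length at most $2\sigma$. The path $\varphi^Ng_j\gamma=g_jf^Nh_j\gamma$ is tangent to $Dg_j(E_f)$, which lies in $\mathcal C$ by (7). By Lemma 1(b), its length is at most $C\nu_N(y_1)$. Since $\nu_N\ge L^{-N}$ and $L^{2N}\delta\le1$, we obtain
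$$\operatorname{dist}(\varphi^Ny_1,\varphi^Ny_2)\le C\nu_N(y_1)+L^N\delta\le (C+1)\nu_N(y_1).$$

By (9) and Lemma 1(d), the left side is at least $A^{-1}\lambda^{-N}\nu_N(y_1)\operatorname{dist}(y_1,y_2)$. The lemma follows. ∎

We now find enough free points to compare derivatives. Let
$$P=\{z_i,\ g_1^{-1}z_i:\ 1\le i\le q\},\qquad\Omega=O\cup g_1^{-1}O,$$
and let $P(b)$ be the open $b$-neighborhood of $P$. By (4), the sets $O$ and $g_1^{-1}O$ are disjoint, and
$$\varphi^k\Omega\cap\Omega=\emptyset\qquad(1\le|k|\le T).\tag{10}$$
Distinct points of $P$ are at least $\sigma/(4Kq)$ apart, which is much larger than $\rho$. Also
$$\Sigma\cup g_1^{-1}\Sigma\subset P(K\rho),\qquad P(\sigma/K)\subset\Omega.$$

A *stable arc* is a compact arc any two of whose points form a stable pair. Every arc in $D$ is stable. By Lemma 1(c), backward iterates of a stable arc remain stable as long as their diameters remain at most $\varepsilon$.

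For $\beta\in\{K,\beta_1\}$, call a stable arc $\gamma$ *$\beta$-safe* if
$$\operatorname{diam}\gamma=\rho/8\qquad\text{and}\qquad\varphi^{-k}\gamma\cap P(\beta\rho)=\emptyset\quad\text{for }1\le k\le m(\beta).$$
Note that an arc of diameter at least $\rho/8$ has, through each of its points, a subarc of diameter exactly $\rho/8$.

**Lemma 5.** *Every $\beta$-safe arc contains a point $x$ with $\varphi^{-k}x\notin P(\beta\rho)$ for all $k\ge1$.*

*Proof.* Let $\gamma$ be $\beta$-safe, and put $m=m(\beta)\le T$. We show that $\gamma'=\varphi^{-m}\gamma$ contains a $\beta$-safe arc.

The arcs $\varphi^{-k}\gamma$, $0\le k\le2m$, have diameter at most $L^{2m}\rho\le\varepsilon$, so they are stable. By Lemma 1(c),
$$\operatorname{diam}\gamma'\ge A^{-1}\lambda^{-m}\rho/8\ge12A\beta\rho.$$

Let $Y$ be the set of $y\in\gamma'$ such that $\varphi^{-k}y\in P(\beta\rho)$ for some $1\le k\le m$. Suppose that $\varphi^{-k}\gamma'$ meets $P(\beta\rho)$ for such a $k$. Its diameter is at most $L^{2m}\rho$, so it lies in $\Omega$ and meets only one of the balls forming $P(\beta\rho)$. By (10), this happens for at most one $k\in[1,m]$. Lemma 1(c) then gives $\operatorname{diam}Y\le2A\beta\rho$.

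If $Y$ is nonempty, some point of $\gamma'$ is thus at distance at least $4A\beta\rho$ from $Y$. A subarc of diameter $\rho/8$ through that point is $\beta$-safe. If $Y$ is empty, any subarc of that diameter is $\beta$-safe.

By induction there are $\beta$-safe arcs $\gamma_0=\gamma$ and $\gamma_{l+1}\subset\varphi^{-m}\gamma_l$. Any point in the intersection of the nested compact sets $\varphi^{lm}\gamma_l$ has the required property. ∎

**Lemma 6.** *There is $u\in\mathbb R^s$ with $|u-u_{i_0}|\le\rho/8$ and*
$$|G_1(u)-G_2(u)|+\|DG_1(u)-DG_2(u)\|\le Ce^{-\alpha n^3}.$$

*Proof.* **A free point with room to spare.** The arc $\Phi(\{u_{i_0}+t\xi_0:|t|\le\rho/8\})$ lies in $D\subset\Omega$ and has diameter at least $\rho/8$. By (10), it contains a $\beta_1$-safe arc. Lemma 5 gives a point $x=\Phi(u)$ on it with
$$\operatorname{dist}(\varphi^{-k}x,P)\ge\beta_1\rho=K\rho+L^{m(K)}\rho\qquad(k\ge1).\tag{11}$$
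In particular, $x$ is free.

**A second free point in each direction.** Let $\xi\in\mathbb R^s$ be a unit vector, and put
$$\gamma=\Phi\big(\{u+t\xi:\ 0\le t\le e^{-n^3}\}\big)\subset D.$$
Let $k\ge0$ be the first time at which $\varphi^{-k}\gamma$ is not contained in $B(\varphi^{-k}x,\rho/4)$. Lemma 1(c), applied to the endpoints of $\gamma$, shows that $k$ exists and that $k\le Cn^3$. Clearly $k\geq 1$.

The arc $\varphi^{-k}\gamma$ has diameter at most $L\rho$, so it is stable. It starts at $\varphi^{-k}x$ and leaves $B(\varphi^{-k}x,\rho/4)$. It therefore contains an arc $\gamma'$ of diameter $\rho/8$ lying in
$$\{y:\ \rho/8\le\operatorname{dist}(y,\varphi^{-k}x)\le\rho/4\}.$$

For $1\le l\le m(K)$, the arc $\varphi^{-l}\gamma'$ lies within $L^{m(K)}\rho/4$ of $\varphi^{-k-l}x$. By (11), $\gamma'$ is $K$-safe. Let $y\in\gamma'$ be given by Lemma 5, and write
$$x'=\varphi^ky=\Phi(u+\tau\xi)\in\gamma.$$

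For $1\le l\le k$, the point $\varphi^{-l}x'$ is within $\rho/4$ of $\varphi^{-l}x$, so it avoids $P(K\rho)$ by (11). For $l>k$ it avoids $P(K\rho)$ by the choice of $y$. Hence $x'$ is free. Moreover $2\tau\ge\operatorname{dist}(x,x')\ge L^{-k}\rho/8$, so
$$e^{-Cn^3}\le\tau\le e^{-n^3}.$$

**Comparison of derivatives.** Put $H=G_1-G_2$. By Lemma 4, both $|H(u)|$ and $|H(u+\tau\xi)|$ are at most $C\lambda^{n^4}$. Since $\|H\|_{C^{1+\alpha}}\le C$, Taylor's formula gives
$$|DH(u)\xi|\le\frac{C\lambda^{n^4}}{\tau}+C\tau^\alpha\le Ce^{-\alpha n^3}.$$
The point $u$ and the constants do not depend on $\xi$. ∎

## 7. The future determines the Jacobian

For an immersion $\psi$ of a domain in $\mathbb R^s$ into $M$, let $J\psi(v)$ be the logarithm of the factor by which $D\psi(v)$ multiplies $s$-dimensional volume.

Let $u$ be given by Lemma 6, and put $k=n^2\le N$. On $\{v\in\mathbb R^s:|v|\le\sigma\}$ define
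$$\psi=f^k\Phi,\qquad\psi_j=f_j^k\Phi=f^kh_j\Phi,\qquad\chi_j=\varphi^kG_j=g_j\psi_j\qquad(j=1,2).$$
The equalities come from (6) and (8). We estimate $J\psi_1(u)-J\psi_2(u)$ in two ways.

### Upper bound

The immersion $\psi_j$ is tangent to $E_f$. Hence
$$R_j(v):=J\chi_j(v)-J\psi_j(v)=\log\big|\det Dg_j|_{E_f(\psi_j(v))}\big|.$$
The points $\psi_j(u)$ and $\psi_j(0)$ lie in $f^kD$, so their leaf distance is at most $4A\sigma\lambda^k$. The bundle $E_f$ is Lipschitz along leaves by (F2), and $g_j\in\mathcal G_K$. Therefore
$$|R_j(u)-R_j(0)|\le C\lambda^{\alpha k}.\tag{12}$$

Now let $v\in\{0,u\}$. By Lemmas 3(2) and 6, the 1-jets of $G_1$ and $G_2$ at $v$ are $Ce^{-\alpha n^3}$-close. The same is then true of the numbers $JG_j(v)$, and of the planes $\Pi_j=DG_j(v)\mathbb R^s$ in the Grassmann bundle of $s$-planes of $M$.

The map $\varphi$ has bounded $C^2$ norm and an $L$-Lipschitz inverse. So its action on the Grassmann bundle is $C$-Lipschitz, as is the function $\Pi\mapsto\log|\det D\varphi|_\Pi|$. By the chain rule,
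$$J\chi_j(v)=JG_j(v)+\sum_{l=0}^{k-1}\log\big|\det D\varphi|_{D\varphi^l\Pi_j}\big|.$$
It follows that
$$|J\chi_1(v)-J\chi_2(v)|\le e^{Ck}e^{-\alpha n^3}\qquad(v\in\{0,u\}).\tag{13}$$

Both $h_1$ and $h_2$ are the identity near $p$, so $J\psi_1(0)=J\psi_2(0)$. Consequently
$$\begin{aligned}J\psi_1(u)-J\psi_2(u)={}&\big[J\chi_1(u)-J\chi_2(u)\big]-\big[J\chi_1(0)-J\chi_2(0)\big]\\&-\big[R_1(u)-R_1(0)\big]+\big[R_2(u)-R_2(0)\big].\end{aligned}$$
Since $k=n^2$, estimates (12) and (13) give
$$|J\psi_1(u)-J\psi_2(u)|\le C\lambda^{\alpha n^2}.\tag{14}$$

### Lower bound

Recall that $i_0\in S_1\setminus S_2$ and $|u-u_{i_0}|\le\rho/8$. For $v$ near $u$ we have, by (5),
$$\psi_2(v)=\psi(v),\qquad\psi_1(v)=\psi\big(u_{i_0}+e^a(v-u_{i_0})\big).$$
Thus
$$J\psi_1(u)-J\psi_2(u)=sa+J\psi(u')-J\psi(u),$$
where $u'=u_{i_0}+e^a(u-u_{i_0})$ satisfies $|u'-u|\le a\rho$.

By (F2), and because $\Phi$ is $C^2$, the function $J\psi$ is Lipschitz with a constant independent of $k$. Therefore
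$$J\psi_1(u)-J\psi_2(u)\ge a(s-C\rho)\ge\tfrac12e^{-n}.\tag{15}$$

For large $n$, (14) and (15) contradict each other. So $\mathcal B$ has no interior point. This proves Proposition 2, and with it the Theorem. ∎
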